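\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\ov}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Nonlinear Hausdorff--Young inequalities]{On Hausdorff--Young inequalities for the nonlinear Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Schur function of a measure $w\,dm+\mu_s$ on the unit circle is the nonlinear Fourier transform of its recurrence coefficients. We represent this transform as an orthogonal series with values in a Hilbert space, and obtain direct and inverse Hausdorff--Young inequalities with the sharp constant~$1$. On the real line, we prove the conjecture of Muscalu, Tao, and Thiele that the Hausdorff--Young constants are uniformly bounded. For even dual exponents we find the best constant, which is that of Babenko and Beckner. We also extend Szeg\H{o}'s theorem to all $L^s$, $0<s<\infty$, with optimal exponents. In particular, if $\log w\in L^s$ for some $s\le1$, then the recurrence coefficients belong to $\ell^{1+1/s}$.
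\end{abstract}

\maketitle

\section{Introduction}

Fix a probability measure $\mu=w\,dm+\mu_s$ with infinite support on the unit circle $\T$. Here $m$ is the normalized Lebesgue measure and $\mu_s$ is singular. Let $\alpha_n$, $n\ge0$, be the recurrence coefficients of the orthogonal polynomials of $\mu$. They lie in the open unit disk $\D$. The Schur function $f\colon\D\to\D$ of $\mu$ is defined by
$$
\frac{1+zf(z)}{1-zf(z)}=\int_\T\frac{\xi+z}{\xi-z}\,d\mu(\xi).
$$
By Geronimus' theorem, Schur's algorithm produces the same coefficients: there are analytic functions $f_n\colon\D\to\D$ such that
\begin{equation}\label{schur}
f_0=f,\qquad f_n=\frac{\alpha_n+zf_{n+1}}{1+\ov{\alpha_n}zf_{n+1}},\qquad n\ge0.
\end{equation}
We refer to \cite{Simon} for these facts. Put
$$
L(\xi)=\log\frac1{1-|f(\xi)|^2},\quad \xi\in\T,
\qquad\qquad
\ell_n=\Bigl(\log\frac1{1-|\alpha_n|^2}\Bigr)^{1/2}.
$$
The function $L$ takes values in $[0,+\infty]$. Since $w=(1-|f|^2)/|1-\xi f|^2$, we have
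\begin{equation}\label{Lw}
L=\log\frac1w-2\log|1-\xi f| .
\end{equation}
The last term has zero mean. It belongs to every $L^s(m)$, $s<\infty$, because its harmonic conjugate is bounded.

If only one coefficient $\alpha_n$ is nonzero, then $f=\alpha_nz^n$ and $\sqrt L\equiv\ell_n$. In general, the first order approximation to $f$ is $\sum\alpha_nz^n$, and the map $\{\alpha_n\}\mapsto f$ is known as the nonlinear Fourier transform \cite{TT}. For finite sequences, $L=\log|a|^2$, where $a$ is the upper left entry of the ordered product
$$
\prod_n\frac1{\sqrt{1-|\alpha_n|^2}}\begin{pmatrix}1&\alpha_n\xi^n\\ \ov{\alpha_n}\xi^{-n}&1\end{pmatrix}.
$$
Szeg\H{o}'s theorem, in the form given by Boyd \cite{Boyd}, plays the role of Parseval's identity: $\int_\T L\,dm=\sum\ell_n^2$. There is also the elementary bound $\sqrt L\le\sum\ell_n$.

The transform has a version on the real line. For $Q\in L^1(\R)$ and $k\in\R$, solve
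\begin{equation}\label{dirac}
\partial_x a=\ov{Q(x)}e^{2\pi ikx}\,b,\qquad \partial_x b=Q(x)e^{-2\pi ikx}\,a,\qquad (a,b)|_{x=-\infty}=(1,0),
\end{equation}
and set $L_Q(k)=\log|a(+\infty,k)|^2$. Here too $\|\sqrt{L_Q}\|_2=\|Q\|_2$ and $\|\sqrt{L_Q}\|_\infty\le\|Q\|_1$.

For a linear map, these two endpoint bounds would give the Hausdorff--Young inequality
\begin{equation}\label{HY}
\bigl\|\sqrt{L_Q}\bigr\|_{p'}\le C_p\|Q\|_p,\qquad 1\le p\le2,\quad \frac1p+\frac1{p'}=1,
\end{equation}
with $C_p=1$. In the nonlinear setting, \eqref{HY} follows from the work of M.~Christ and A.~Kiselev \cite{CK}, but their constants blow up as $p\to2$. C.~Muscalu, T.~Tao, and C.~Thiele \cite{MTT} conjectured that $C_p$ can be taken independent of $p$; see \cite{TT} for the discrete problem. V.~Kova\v{c} \cite{Kovac} proved this in the Cantor group model, where the exponentials are replaced by characters of a $d$-adic group. Variational forms of \eqref{HY}, again with constants depending on $p$, were found by R.~Oberlin, A.~Seeger, T.~Tao, C.~Thiele, J.~Wright \cite{OSTTW} and by D.~Oliveira e Silva \cite{OeS}. V.~Kova\v{c}, D.~Oliveira e Silva, and J.~Rup\v{c}i\'c \cite{KOR1}, \cite{KOR2} studied whether the best constants are the same as in the linear theory. These are $1$ for sequences and
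$$
B_p=\bigl(p^{1/p}\big/(p')^{1/p'}\bigr)^{1/2}
$$
on the line, by theorems of K.~Babenko \cite{Babenko} and W.~Beckner \cite{Beckner}. They obtained such bounds for certain classes of data with small $\ell^1$ or $L^1$ norm. Recent work on pointwise convergence and maximal estimates for the same transform includes A.~Poltoratski \cite{P24}, \cite{P26} and S.~Denisov \cite{D26}. To our knowledge, the conjecture on uniform constants has remained open both on the line and for sequences.

\medskip

Our starting point is the paper of R.~Bessonov \cite{B}. With a view to estimates for the nonlinear Fourier transform, he bounds the rate of convergence in universality limits by the square root of the entropy function
$$
\K_\mu(z)=\log\int_\T P_z\,d\mu-\int_\T P_z\log w\,dm,\qquad P_z(\xi)=\frac{1-|z|^2}{|\xi-z|^2},
$$
see also \cite{BD}. This square root turns out to be a Hilbert space norm. If $\log w\in L^1(m)$, then
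\begin{equation}\label{variance}
\K_\mu(z)=\int_\T\bigl\|J(\xi f(\xi))-J(zf(z))\bigr\|^2P_z(\xi)\,dm(\xi),
\qquad
J(u)=\Bigl(\frac{u^j}{\sqrt j}\Bigr)_{j\ge1}.
\end{equation}

\medskip

In this paper, we show that the map $J$ turns Schur's algorithm into an orthogonal series whose terms have constant length. Linear interpolation then becomes available. The first result is the sharp inequality on the circle, together with its inverse.

\begin{Thm}\label{t1}
Let $1\le p\le2$. For every probability measure $\mu$ with infinite support on $\T$,
$$
\bigl\|\sqrt L\bigr\|_{L^{p'}(m)}\le\|\{\ell_n\}\|_{\ell^p},
\qquad
\|\{\ell_n\}\|_{\ell^{p'}}\le\bigl\|\sqrt L\bigr\|_{L^p(m)}.
$$
\end{Thm}

Both inequalities become equalities when only one coefficient is nonzero.

To state the result on the line, put $B_p^*=B_p$ for $p'\in\{2,4,6,\dots,\infty\}$. Between consecutive even values of $p'$, extend $\log B_p^*$ linearly in $1/p'$. We will check that
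\begin{equation}\label{Bstar}
B_p\le B_p^*\le\min(1,\,1.02\,B_p),\qquad 1\le p\le2.
\end{equation}

\begin{Thm}\label{t2}
Let $1\le p\le2$ and $Q\in L^1(\R)$. Then
\begin{equation}\label{main}
\bigl\|\sqrt{L_Q}\bigr\|_{p'}\le B_p^*\|Q\|_p .
\end{equation}
If also $Q\in L^2(\R)$, then $\|Q\|_{p'}\le B_p^*\|\sqrt{L_Q}\|_p$. Inequality \eqref{main} fails with any constant smaller than $B_p$. In particular, it is sharp whenever $p'$ is an even integer.
\end{Thm}

Thus the conjecture of Muscalu, Tao, and Thiele holds with $C_p=1$. For $p'$ other than an even integer, we do not know whether $B_p^*$ can be replaced by $B_p$.

The orthogonal series is also useful when $\log w$ is not integrable. For such measures, E.~Rakhmanov \cite{Rakh} proved that $\alpha_n\to0$ if $w>0$ almost everywhere. Bounds for $\limsup|\alpha_n|$ in terms of the size of $\{w=0\}$ are known as well; see Chapter~9 of \cite{Simon}. The next theorem contains both Rakhmanov's theorem and the implication $\log w\in L^1\Rightarrow\{\alpha_n\}\in\ell^2$. We write $x_+=\max(x,0)$.

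\begin{Thm}\label{t3}
For every probability measure $\mu$ with infinite support on $\T$ and every measurable set $E\subset\T$,
$$
\sum_{n\ge0}\bigl(|\alpha_n|-2m(E)\bigr)_+^2
\le\int_{\T\setminus E}L\,dm
\le\int_{\T\setminus E}\log\frac1w\,dm+m(E)\log4 .
$$
\end{Thm}

To recover Rakhmanov's theorem, take $E=\{w<\varepsilon\}$ and let $\varepsilon\to0$. In Section~\ref{s5} we show that the factor $2$ cannot be replaced by a number smaller than $\pi/2$. Our last result places Szeg\H{o}'s theorem, which is the case $s=1$, in a scale.

\begin{Thm}\label{t4}
Let $0<s<\infty$ and $p=1+1/s$.
\begin{itemize}
\item[(a)] If $s\le1$ and $\log w\in L^s(m)$, then $\{\alpha_n\}\in\ell^p$. Moreover,
$$
\sum_{n\ge0}|\alpha_n|^p\le4^{1/s}\|L\|_{L^s(m)}.
$$
\item[(b)] If $s\ge1$ and $\{\alpha_n\}\in\ell^p$, then $\log w\in L^s(m)$.
\end{itemize}
The exponent $p$ cannot be decreased in {\rm(a)} or increased in {\rm(b)}.
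\end{Thm}

No regularity of $w$ is assumed in (a), and $\mu_s$ is arbitrary. For earlier estimates of the Szeg\H{o} minimum and of Christoffel functions when the logarithmic integral diverges, see A.~Borichev, A.~Kononova, M.~Sodin \cite{BKS} and P.~Gubkin \cite{Gubkin}. The variational bounds in \cite{OSTTW}, \cite{OeS} lead to the conclusion of (b) with any exponent smaller than $s$.

Three classical ideas enter the proofs. The map $J$ comes from the reproducing kernel of the Dirichlet space. It realizes the fact, due to J.~Faraut and K.~Harzallah \cite{FH}, that $\sqrt{\log\cosh d}$ is a Hilbertian metric when $d$ is the hyperbolic distance. The Hausdorff--Young inequality for bounded orthonormal systems is due to F.~Riesz \cite{Riesz}. The monotone change of variables in Lemma~\ref{l33} is borrowed from F.~Barthe's proof of the sharp Young inequality \cite{Barthe}.

\section{Proof of Theorem \ref{t1}}

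Let $H$ be the complex Hilbert space of square summable sequences $(x_j)_{j\ge1}$, with inner product linear in the first argument. The map $J\colon\D\to H$ from \eqref{variance} is analytic, $J(0)=0$, and
$$
\langle J(u),J(v)\rangle=-\log(1-u\bar v),\qquad u,v\in\D,
$$
with the principal branch of the logarithm. In particular, $\|J(\alpha_n)\|=\ell_n$, and $\|J(f)\|^2=L$ wherever $|f|<1$.

\begin{Lem}\label{l21}
Let $M$ be a conformal automorphism of $\D$. For all $u,u',v,v'\in\D$,
$$
\langle J(Mu)-J(Mu'),\,J(Mv)-J(Mv')\rangle=\langle J(u)-J(u'),\,J(v)-J(v')\rangle .
$$
\end{Lem}

\begin{proof}
If $Mu=e^{i\theta}(u-c)/(1-\bar cu)$, then
$$
1-Mu\,\ov{Mv}=\frac{(1-|c|^2)(1-u\bar v)}{(1-\bar cu)(1-c\bar v)}.
$$
Hence the two sides of the asserted identity have the same exponential. They are continuous on $\D^4$ and vanish for $u=u'$, so they coincide.
\end{proof}

For $|z|\le1$, define
$$
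\tau_n(u)=\frac{\alpha_n+zu}{1+\ov{\alpha_n}zu},\qquad
M_n=\tau_0\circ\dots\circ\tau_{n-1},\qquad r_n(z)=M_n(0),
$$
where $M_0$ is the identity. When $z=\xi\in\T$, each $M_n$ is an automorphism of $\D$. By \eqref{schur}, we have $f=M_n(f_n)$. Also, $r_{n+1}=M_n(\alpha_n)$. The functions $r_n$ are the Schur approximants of $f$, and they converge to $f$ in $\D$. On $\T$ we put
$$
\Delta_n=J(r_{n+1})-J(r_n),\qquad\text{so that}\qquad J(r_N)=\sum_{n<N}\Delta_n.
$$
Lemma~\ref{l21} with $M=M_n$ gives, at every point of $\T$,
\begin{equation}\label{key}
\langle J(M_nv)-J(r_n),\,\Delta_n\rangle=-\log(1-\ov{\alpha_n}v),\qquad v\in\D.
\end{equation}

\begin{Lem}\label{l22}
We have $\|\Delta_n(\xi)\|=\ell_n$ for all $\xi\in\T$, and the functions $\Delta_n$ are pairwise orthogonal in $L^2(m,H)$. If $\sum\ell_n^2<\infty$, then $|f|<1$ almost everywhere and $J(f)=\sum_n\Delta_n$ in $L^2(m,H)$.
\end{Lem}

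\begin{proof}
The first claim is \eqref{key} with $v=\alpha_n$. For $j>n$, we have $r_j=M_n(v_j)$, where $v_j=\tau_n\circ\dots\circ\tau_{j-1}(0)$. As a function of $z$, $v_j$ is analytic in $\ov\D$, takes values in $\D$, and equals $\alpha_n$ at the origin. By \eqref{key} and the mean value theorem,
$$
\int_\T\langle J(r_j)-J(r_n),\Delta_n\rangle\,dm=-\log(1-|\alpha_n|^2),\qquad j>n.
$$
Subtracting these identities for $j+1$ and $j$, we see that $\Delta_j\perp\Delta_n$.

If $\sum\ell_n^2<\infty$, then $J(r_N)$ converges in $L^2(m,H)$ to some function $S$. The first coordinate of $J(r_N)$ is $r_N$, so its $L^2$-limit is $f$. Passing to a subsequence that converges almost everywhere, we find that $S$ has coordinates $f^j/\sqrt j$. Since $S(\xi)\in H$, we get $|f|<1$ and $S=J(f)$ almost everywhere.
\end{proof}

The next lemma identifies the coefficients of $J(f)$ without any assumption on~$\mu$.

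\begin{Lem}\label{l23}
For every $n\ge0$, there is a bounded function $c_n$ on $\T$ such that
$$
\int_\T c_n\,dm=\ell_n^2,\qquad \Re c_n\le\log\frac{1+|\alpha_n|}{1-|\alpha_n|},
$$
and $c_n=\langle J(f),\Delta_n\rangle$ almost everywhere on the set $\{|f|<1\}$.
\end{Lem}

\begin{proof}
On $\T$, let $u_n=M_n^{-1}(0)\in\D$. Formula \eqref{key} with $v=u_n$ shows that
$$
\langle J(r_n),\Delta_n\rangle=\log(1-\ov{\alpha_n}u_n).
$$
This function has zero mean by Lemma~\ref{l22}. Define
$$
c_n=\log(1-\ov{\alpha_n}u_n)-\log(1-\ov{\alpha_n}f_n).
$$
The bound for $\Re c_n$ is immediate. The function $-\log(1-\ov{\alpha_n}f_n)$ is bounded and analytic in $\D$, and equals $\ell_n^2$ at the origin. This gives the mean of $c_n$. Where $|f|<1$, we also have $|f_n|<1$, and \eqref{key} with $v=f_n$ gives the last claim.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t1}.}
Discard the indices with $\alpha_n=0$ and put $e_n=\Delta_n/\ell_n$. By Lemma~\ref{l22}, the linear map $\{x_n\}\mapsto\sum x_ne_n$ is a contraction from $\ell^1$ to $L^\infty(m,H)$ and from $\ell^2$ to $L^2(m,H)$. The Riesz--Thorin theorem, which holds for $H$-valued functions with the same proof, gives
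\begin{equation}\label{riesz}
\Bigl\|\sum x_ne_n\Bigr\|_{L^{p'}(m,H)}\le\|\{x_n\}\|_{\ell^p}.
\end{equation}
If $\{\ell_n\}\in\ell^p$, then $J(f)=\sum\ell_ne_n$ by Lemma~\ref{l22}. Taking $x_n=\ell_n$, we obtain the first inequality.

Now let $\sqrt L\in L^p(m)$. Then $|f|<1$ almost everywhere, and Lemma~\ref{l23} shows that $\int_\T\langle J(f),e_n\rangle\,dm=\ell_n$. For every finite sequence $x_n\ge0$, H\"older's inequality and \eqref{riesz} give
$$
\sum x_n\ell_n=\int_\T\Bigl\langle J(f),\sum x_ne_n\Bigr\rangle\,dm\le\bigl\|\sqrt L\bigr\|_{L^p(m)}\|\{x_n\}\|_{\ell^p}.
$$
The second inequality follows by duality. \qed

\medskip

Let us also verify \eqref{variance}. The Poisson integral of $\mu$ equals $(1-|zf|^2)/|1-zf|^2$, and $1-zf$ is an outer function. So \eqref{Lw} gives
$$
\K_\mu(z)=\int_\T\|J(\xi f(\xi))\|^2P_z(\xi)\,dm(\xi)-\|J(zf(z))\|^2.
$$
The coordinates of $J(zf(z))$ are bounded analytic functions. Hence $J(zf(z))$ is the mean of $J(\xi f(\xi))$ with respect to $P_z\,dm$, and the right hand side is the variance.

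\section{Proof of Theorem \ref{t2}}

Fix $Q\in L^1(\R)$, and let $a(x,k)$, $b(x,k)$ solve \eqref{dirac}. We have $|a|^2-|b|^2=1$, and $G=\left(\begin{smallmatrix}a&\bar b\\ b&\bar a\end{smallmatrix}\right)$ is a fundamental matrix of the system. For $y\le x$, denote by $A(y,x;k)$ the first component of the solution that equals $(1,0)$ at the point $y$. It is the upper left entry of $G(x,k)G(y,k)^{-1}$. With $r=\bar b/a\in\D$, this means that
\begin{equation}\label{Ayx}
A(y,x;k)=a(x,k)\,\ov{a(y,k)}\,\bigl(1-r(x,k)\ov{r(y,k)}\bigr).
\end{equation}

The function $A(y,x;\cdot)$ extends to an entire function, and for $\Im z\ge0$ we have
\begin{equation}\label{Abounds}
|A(y,x;z)|\ge1,\qquad |A(y,x;z)-1|\le\cosh\Bigl(\int_y^x|Q|\Bigr)-1.
\end{equation}
Indeed, multiply the second component of the solution by $e^{2\pi izx}$ and call the result $B$. Then $\partial_xA=\bar QB$ and $\partial_xB=2\pi izB+QA$. Therefore,
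$$
\partial_x(|A|^2-|B|^2)=4\pi\Im z\,|B|^2\ge0,
$$
which gives the first bound. The second one follows by iterating the Volterra equations.

Define a continuous $H$-valued function $K$ and a linear operator $T$ by
$$
K(x,k)=\frac{e^{2\pi ikx}}{a(x,k)^2}\Bigl(\sqrt j\,r(x,k)^{j-1}\Bigr)_{j\ge1},
\qquad
Tg(k)=\int_\R g(x)K(x,k)\,dx,\quad g\in L^1(\R).
$$
The operator $T$ depends on $Q$, but our bounds for it will not.

\begin{Lem}\label{l31}
We have $\|T\bar Q(k)\|^2=L_Q(k)$ and
\begin{equation}\label{gram}
\langle K(x,k),K(y,k)\rangle=\frac{e^{2\pi ik(x-y)}}{A(y,x;k)^2},\qquad y\le x.
\end{equation}
In particular, $\|K(x,k)\|=1$.
\end{Lem}

\begin{proof}
From \eqref{dirac} we get $\partial_xr=\bar Qe^{2\pi ikx}a^{-2}$. Thus $\partial_xJ(r)=\bar QK$ and $T\bar Q(k)=J(r(+\infty,k))$. Since $1-|r|^2=|a|^{-2}$, the first claim follows. Formula \eqref{gram} is a consequence of \eqref{Ayx} and the identity $\sum_{j\ge1}ju^{j-1}=(1-u)^{-2}$.
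\end{proof}

We need Plancherel's identity for $T$ and, more generally, for tensor powers of $K$ along monotone curves.

\begin{Lem}\label{l32}
Let $x_1,\dots,x_n$ be continuous increasing functions on $\R$ such that $x_1(t)+\dots+x_n(t)=t$. For every $h\in L^1(\R)\cap L^2(\R)$,
$$
\int_\R\Bigl\|\int_\R h(t)\bigotimes_{j=1}^nK(x_j(t),k)\,dt\Bigr\|_{H^{\otimes n}}^2dk=\|h\|_2^2 .
$$
\end{Lem}

\begin{proof}
For $t'\le t$ and $\Im z\ge0$, put
$$
\theta(t',t;z)=\prod_{j=1}^nA(x_j(t'),x_j(t);z)^{-2}.
$$
By \eqref{Abounds}, $|\theta|\le1$. Since $x_j(t)-x_j(t')\le t-t'$, the same bounds show that $\theta\to1$ as $t-t'\to0$, uniformly in $t$ and $z$. The function
$$
\Phi(z)=2\iint_{t'<t}h(t)\ov{h(t')}\,e^{2\pi iz(t-t')}\,\theta(t',t;z)\,dt'\,dt
$$
is bounded and analytic in the upper half-plane, and continuous up to $\R$. By \eqref{gram}, $\Re\Phi(k)$ equals the squared norm in the statement. In particular, it is nonnegative. The Poisson formula and monotone convergence give
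$$
\int_\R\Re\Phi(k)\,dk=\lim_{\eta\to+\infty}\int_\R\frac{\eta^2}{k^2+\eta^2}\Re\Phi(k)\,dk=\lim_{\eta\to+\infty}\pi\eta\Re\Phi(i\eta).
$$
On the other hand,
$$
\pi\eta\,\Phi(i\eta)=\int_0^\infty2\pi\eta\, e^{-2\pi\eta\sigma}\Bigl(\int_\R h(t)\ov{h(t-\sigma)}\,\theta(t-\sigma,t;i\eta)\,dt\Bigr)d\sigma .
$$
The inner integral is bounded in modulus by $\|h\|_2^2$. It tends to $\|h\|_2^2$ as $\sigma\to0$, uniformly in $\eta$. So the limit above equals $\|h\|_2^2$.
\end{proof}

For $n=1$, the lemma says that $T$ is an isometry in the $L^2$-norms. Also, $T$ is a contraction from $L^1(\R)$ to $L^\infty(\R,H)$. By interpolation, this already proves \eqref{HY} with $C_p=1$. The following lemma gives the sharp constants.

\begin{Lem}\label{l33}
If $p'=2n$ is an even integer, then $\|Tg\|_{L^{p'}(\R,H)}\le B_p\|g\|_p$ for all $g\in L^1(\R)\cap L^p(\R)$.
\end{Lem}

\begin{proof}
The case $n=1$ is settled, so let $n\ge2$. By approximation and Fatou's lemma, we may assume that $g$ is continuous and has compact support. It suffices to prove that $\|Tg\|_{p'}\le B_p\|\tilde g\|_p$ for every continuous, strictly positive function $\tilde g\in L^p(\R)$ with $\tilde g\ge|g|$. Let $\gamma(X)=e^{-\pi X^2}$. Multiplying $g$ and $\tilde g$ by a constant, we arrange that $\|\tilde g\|_p=\|\gamma\|_p=p^{-1/(2p)}$.

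Define an increasing $C^1$-diffeomorphism $\psi$ of $\R$ by
$$
\int_{-\infty}^{\psi(X)}\tilde g^p=\int_{-\infty}^X\gamma^p.
$$
Then $\tilde g(\psi)^p\,\psi'=\gamma^p$. Since $2/p=2-1/n$, this can be rewritten as
\begin{equation}\label{transport}
\tilde g(\psi)^2\,(\psi')^{2-1/n}=\gamma^2 .
\end{equation}
Substitute $x_j=\psi(X_j)$ in the $n$-fold integral for $(Tg)^{\otimes n}$. Write $X_j=Y_j+\tau$, where $\tau\in\R$ and $Y$ lies in the hyperplane $\Pi=\{Y_1+\dots+Y_n=0\}$. Then $dX=\sqrt n\,dY\,d\tau$ and $|X|^2=|Y|^2+n\tau^2$. We get
$$
(Tg(k))^{\otimes n}=\sqrt n\int_\Pi F_Y(k)\,dY,\qquad
F_Y(k)=\int_\R W(\tau)\bigotimes_{j=1}^nK(\psi(X_j),k)\,d\tau,
$$
where $W(\tau)=\prod_jg(\psi(X_j))\psi'(X_j)$.

Fix $Y$ and take $t=\sum_j\psi(X_j)$ as a new variable. We have $dt/d\tau=\sum_j\psi'(X_j)$. Lemma~\ref{l32} applies with $x_j(t)=\psi(X_j)$ and $h=W\,d\tau/dt$. Together with the inequality of arithmetic and geometric means and with \eqref{transport}, it gives
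\begin{align*}
\int_\R\|F_Y(k)\|^2dk
&=\int_\R\frac{|W(\tau)|^2}{\sum_j\psi'(X_j)}\,d\tau
\le\frac1n\int_\R\prod_{j=1}^n\tilde g(\psi(X_j))^2\,\psi'(X_j)^{2-1/n}\,d\tau\\
&=\frac1n\int_\R e^{-2\pi(|Y|^2+n\tau^2)}\,d\tau=\frac{e^{-2\pi|Y|^2}}{n\sqrt{2n}} .
\end{align*}
By Minkowski's inequality,
$$
\|Tg\|_{2n}^n=\|(Tg)^{\otimes n}\|_2\le\sqrt n\int_\Pi\|F_Y\|_2\,dY\le(2n)^{-1/4}\int_\Pi e^{-\pi|Y|^2}dY=(2n)^{-1/4}.
$$
Hence $\|Tg\|_{p'}\le(p')^{-1/(2p')}=B_p\|\tilde g\|_p$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t2}.}
Lemma~\ref{l33} and the Riesz--Thorin theorem between consecutive even values of $p'$ give
\begin{equation}\label{Tbound}
\|Tg\|_{p'}\le B_p^*\|g\|_p,\qquad g\in L^1(\R)\cap L^p(\R).
\end{equation}
For $p=1$, this holds because $\|K\|=1$. Taking $g=\bar Q$ and using Lemma~\ref{l31}, we obtain \eqref{main}.

Let $Q\in L^1\cap L^2$, and let $g$ be continuous with compact support. Polarizing the identity of Lemma~\ref{l32} for $n=1$ and using \eqref{Tbound}, we get
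$$
\Bigl|\int_\R Qg\,dx\Bigr|=\Bigl|\int_\R\langle T\bar Q,Tg\rangle\,dk\Bigr|\le B_p^*\bigl\|\sqrt{L_Q}\bigr\|_p\|g\|_p .
$$
This proves the inverse inequality.

For $Q=\varepsilon\gamma$, we have $b(+\infty,k)/\varepsilon\to\widehat\gamma(k)=\gamma(k)$ as $\varepsilon\to0$. Since $L_Q=\log(1+|b|^2)$, Fatou's lemma shows that any admissible constant in \eqref{main} is at least $\|\gamma\|_{p'}/\|\gamma\|_p=B_p$.

It remains to check \eqref{Bstar}. With $\sigma=1/p'\in[0,1/2]$, we have
$$
\log B_p=\tfrac12\bigl(\sigma\log\sigma-(1-\sigma)\log(1-\sigma)\bigr).
$$
This function vanishes at both endpoints, and its second derivative lies between $0$ and $1/(2\sigma)$. By convexity, $B_p\le B_p^*\le1$. On the interval $[\frac1{2n+2},\frac1{2n}]$, the error of linear interpolation is at most
$$
\frac{n+1}8\cdot\frac1{4n^2(n+1)^2}\le\frac1{64},
$$
and $e^{1/64}<1.02$. \qed

\medskip

Inequality \eqref{main} extends to all $Q\in L^p(\R)$. Indeed, \eqref{Ayx} gives
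$$
\log|A(y,x;k)|^2=\|J(r(x,k))-J(r(y,k))\|^2.
$$
Let $Q_N$ be the restriction of $Q$ to $[-N,N]$. By the triangle inequality and \eqref{main}, the functions $\sqrt{L_{Q_N}}$ form a Cauchy sequence in $L^{p'}(\R)$. Their limit satisfies the same bound.

\section{Proofs of Theorems \ref{t3} and \ref{t4}}

\noindent{\bf Proof of Theorem \ref{t3}.}
The second inequality follows from \eqref{Lw}, because $\log|1-\xi f|$ has zero mean and does not exceed $\log2$.

To prove the first one, assume that $L$ is integrable over $\T\setminus E$. For the indices with $\alpha_n\ne0$, put
$$
y_n=\int_{\T\setminus E}\langle J(f),e_n\rangle\,dm,\qquad e_n=\Delta_n/\ell_n.
$$
By Lemma~\ref{l22} and Bessel's inequality, $\sum|y_n|^2\le\int_{\T\setminus E}L\,dm$. Splitting the integral of $c_n$ in Lemma~\ref{l23} into the parts over $E$ and $\T\setminus E$, we get
$$
\ell_n^2\le m(E)\log\frac{1+|\alpha_n|}{1-|\alpha_n|}+\ell_n|y_n| .
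$$
For $0\le x<1$, we have
$$
x\log\frac{1+x}{1-x}=2\sum_{j\ge1}\frac{x^{2j}}{2j-1}\le2\log\frac1{1-x^2}.
$$
So the first term on the right is at most $2m(E)\ell_n^2/|\alpha_n|$. Since $\ell_n\ge|\alpha_n|$, it follows that
$$
|y_n|\ge\frac{\ell_n}{|\alpha_n|}\bigl(|\alpha_n|-2m(E)\bigr)_+\ge\bigl(|\alpha_n|-2m(E)\bigr)_+ .
$$
Summing the squares completes the proof. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{t4}.}
By \eqref{Lw}, the conditions $\log w\in L^s(m)$ and $L\in L^s(m)$ are equivalent. The case $s=1$ is Theorem~\ref{t1} with $p=2$. Optimality of the exponents is proved in Section~\ref{s6}.

(a) Let $s<1$, and let $L^*$ be the decreasing rearrangement of $L$ on $(0,1)$. For $\lambda\in(0,1)$, apply Theorem~\ref{t3} to a set $E$ of measure $\lambda$ on which $L$ takes its largest values. This gives
$$
\sum_{|\alpha_n|\ge4\lambda}|\alpha_n|^2\le4\int_\lambda^1L^*(t)\,dt.
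$$
Multiply by $(p-2)\lambda^{p-3}$ and integrate over $\lambda\in(0,1)$. We obtain
$$
\sum_{n\ge0}|\alpha_n|^p\le4^{p-1}\int_0^1t^{p-2}L^*(t)\,dt .
$$
Since $L^*(t)\le\|L\|_s\,t^{-1/s}$ and $p-2=(1-s)/s$, the integrand is at most $\|L\|_s^{1-s}L^*(t)^s$. Its integral is at most $\|L\|_s$, as required.

(b) Let $s>1$, so that $1<p<2$ and $\{\ell_n\}\in\ell^p$. Put $\ell_{\max}=\max_n\ell_n$. Let $d$ be the hyperbolic distance in $\D$, normalized by $d(0,u)=\log\frac{1+|u|}{1-|u|}$. Then
\begin{equation}\label{dist}
\|J(u)-J(v)\|^2\le d(u,v)\le\|J(u)-J(v)\|^2+\log4 .
\end{equation}
This is clear for $v=0$, and the general case follows from Lemma~\ref{l21}.

Let $\lambda\ge1$, and let $S$ be a set of indices with $\sum_{n\in S}\ell_n\le\lambda$. Split the nonnegative integers into consecutive intervals $I$, ending each interval as soon as $\sum_{n\in I\cap S}\ell_n\ge1$. There are at most $2\lambda$ intervals, the last one is infinite, and $\sum_{n\in I\cap S}\ell_n\le1+\ell_{\max}$ for each of them. Apply the triangle inequality for $d$ to the points $r_n$ corresponding to the endpoints of these intervals, with $r_0=0$ and $r_\infty=f$. By \eqref{dist} and Lemma~\ref{l22},
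$$
L\le d(0,f)\le\sum_I\Bigl(\Bigl\|\sum_{n\in I}\Delta_n\Bigr\|^2+\log4\Bigr)
\le C\lambda+2\sum_I\Bigl\|\sum_{n\in I\setminus S}\Delta_n\Bigr\|^2
$$
almost everywhere, where $C$ depends only on $\ell_{\max}$. Orthogonality now gives
\begin{equation}\label{tail}
\int_\T(L-C\lambda)_+\,dm\le2\sum_{n\notin S}\ell_n^2 .
\end{equation}

Let $\ell_1^*\ge\ell_2^*\ge\dots$ be the decreasing rearrangement of $\{\ell_n\}$, and let $\Sigma_j=\ell_1^*+\dots+\ell_j^*$. Choose $S$ to consist of the indices of those $\ell_j^*$ for which $\Sigma_j\le\lambda$. Multiply \eqref{tail} by $\lambda^{s-2}$ and integrate over $\lambda\ge1$. On the set where $L\ge4C$, the range $L/(4C)\le\lambda\le L/(2C)$ contributes at least a constant multiple of $L^s$. Therefore,
$$
\int_{\{L\ge4C\}}L^s\,dm\le C'\sum_j(\ell_j^*)^2\,\Sigma_j^{s-1}.
$$
With $R=\|\{\ell_n\}\|_{\ell^p}$, we have $\Sigma_j\le Rj^{1-1/p}$ and $\ell_j^*\le Rj^{-1/p}$. Since $(s-1)(1-1/p)=(2-p)/p$, the products $(\ell_j^*)^{2-p}\Sigma_j^{s-1}$ are bounded. So the last series is at most a constant times $\sum_j(\ell_j^*)^p$, and $L\in L^s(m)$. \qed

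\section{Example: constant coefficients}\label{s5}

Let $\alpha_n=\alpha\in(0,1)$ for all $n$. Then $f_1=f$, and \eqref{schur} becomes
$$
\alpha zf^2+(1-z)f-\alpha=0.
$$
For $\xi=e^{i\theta}$, $|\theta|\le\pi$, put $g=e^{i\theta/2}f(\xi)$ and $\sigma=\sin(\theta/2)$. Then $\alpha g^2-2i\sigma g-\alpha=0$ and $|g|\le1$. Hence $|f|=1$ on the arc $E=\{|\sigma|\le\alpha\}$, while
$$
|f(\xi)|=\frac{\alpha}{|\sigma|+\sqrt{\sigma^2-\alpha^2}},\qquad \xi\in\T\setminus E.
$$
Thus $L$ has only logarithmic singularities on $\T\setminus E$ and is integrable there.

If Theorem~\ref{t3} holds with $c\,m(E)$ in place of $2m(E)$, then the series on its left hand side converges for this measure. This forces
$$
\alpha\le c\,m(E)=\frac{2c}\pi\arcsin\alpha .
$$
Letting $\alpha\to0$, we get $c\ge\pi/2$.

\section{Sharpness of Theorem \ref{t4}}\label{s6}

Recall that every sequence in $\D$ is the sequence of recurrence coefficients of some measure.

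We start with part (a). For $s=1$, it suffices to take a sequence that lies in $\ell^2$ but in no $\ell^t$ with $t<2$. Let $s<1$ and $2\le t<1+1/s$. Choose $\beta$ with $t-1<\beta<1/s$, and consider the probability measure $\mu=w\,dm$ with
$$
w(e^{i\theta})=C_\beta\exp(-|\theta|^{-\beta}),\qquad|\theta|\le\pi.
$$
Then $\log w\in L^s(m)$. We claim that $\{\alpha_n\}\notin\ell^t$.

For a large even $N$, put $\delta=(2N)^{-1/(\beta+1)}$ and $c=\cos(\delta/2)$. Let $T_N$ be the Chebyshev polynomial of degree $N$. The formula
$$
P(e^{i\theta})=2c^Ne^{iN\theta/2}\,T_N\Bigl(\frac{\cos(\theta/2)}c\Bigr)
$$
defines a monic polynomial $P$ of degree $N$. For $\delta\le|\theta|\le\pi$, we have $|P|^2\le4c^{2N}\le4e^{-N\delta^2/4}$. For $|\theta|\le\delta$, we have
$$
|P|^2\le4(1+\sin(\delta/2))^{2N}\le4e^{N\delta},\qquad w\le C_\beta e^{-2N\delta}.
$$
The minimum of $\int|P|^2d\mu$ over monic polynomials of degree $N$ equals $\prod_{n<N}(1-|\alpha_n|^2)$. Consequently,
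$$
\sum_{n<N}\ell_n^2\ge\frac{N\delta^2}4-O(1),\qquad N\delta^2=2^{-2/(\beta+1)}N^{1-2/(\beta+1)}.
$$
If $\{\alpha_n\}$ were in $\ell^t$, H\"older's inequality would bound this sum by $O(N^{1-2/t})$. This is impossible, because $2\le t<\beta+1$.

We turn to part (b). Let $s\ge1$ and $t>p=1+1/s$. Choose $\kappa$ with $1/t<\kappa<1/p$, and let $\alpha_n=(n+2)^{-\kappa}$. This sequence lies in $\ell^t$. We claim that $L\notin L^s(m)$.

On $\T$, formula \eqref{schur} gives
$$
1-|f_n|^2=\frac{(1-\alpha_n^2)(1-|f_{n+1}|^2)}{|1+\alpha_n\xi f_{n+1}|^2}.
$$
Hence $L\ge2\sum_{n<N}\log|1+\alpha_n\xi f_{n+1}|$. For $\rho\in(0,1)$, it follows that
\begin{equation}\label{poisson}
\int_\T LP_\rho\,dm\ge2\sum_{n<N}\log\bigl(1+\alpha_n\rho f_{n+1}(\rho)\bigr).
\end{equation}
Here $f_n(\rho)\in[0,1)$, since all coefficients are positive. Take $\delta=\alpha_{2N}$ and $\rho=1-\delta/4$. For $n\le2N$,
$$
1-f_n(\rho)=\frac{(1-\alpha_n)(1-\rho f_{n+1}(\rho))}{1+\alpha_n\rho f_{n+1}(\rho)}\le(1-\delta)\bigl(1-f_{n+1}(\rho)\bigr)+\frac\delta4 .
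$$
Iterating, we get $1-f_n(\rho)\le1/4+(1-\delta)^N$ for $n\le N$. Since $N\delta\to\infty$, this is at most $1/2$ for large $N$. The right hand side of \eqref{poisson} is then at least a constant multiple of $N\delta$, which is comparable to $\delta^{1-1/\kappa}$. If $L$ were in $L^s(m)$, H\"older's inequality would bound the left hand side by $O(\delta^{-1/s})$. As $1/\kappa-1>1/s$, we reach a contradiction. This completes the proof of Theorem~\ref{t4}.

\end{document}
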